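\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sfL}{\mathsf L}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

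\title[A sharp threshold for the Einstein relation]{A sharp threshold for the Einstein relation\\ in bounded random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Einstein relation can fail in a bounded, smooth and mixing random potential, in every dimension $d\ge2$: the diffusivity can be arbitrarily close to that of a free particle while the mobility is arbitrarily close to zero. For potentials built on a Poisson cloud of grains we find the exact threshold: the relation holds for all such potentials if and only if the radius of the grains has a finite moment of order $d$. For general potentials, it holds when the mixing rate is a large enough power of $1/\log$, and it can fail at the rate $1/\log$. The results cover both the overdamped and the kinetic Langevin dynamics.
\end{abstract}

\maketitle
\tableofcontents

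\section{Introduction}

\subsection{The question at hand}

A particle in a disordered medium at thermal equilibrium diffuses with some matrix $D$. The \emph{Einstein relation} predicts that a small constant force $\lambda e$ gives it the velocity $\lambda De+o(\lambda)$. It is widely expected for reversible dynamics that behave diffusively; see the introductions of~\cite{GMP,GGN,GMM}. Arbitrarily deep traps are an obvious obstruction, but a bounded potential has none.

For bounded potentials, ergodicity alone yields the central limit theorem~\cite{PV,KLO}. It also yields the weak form of the relation due to Lebowitz and Rost~\cite{LR}, in which the particle is observed up to times of order $\lambda^{-2}$. The relation itself, in which $t\to\infty$ before $\lambda\to0$, is much harder. It holds in periodic media (see~\cite{Rod} for a particle with inertia). Gantert, Mathieu and Piatnitski~\cite{GMP} proved it for overdamped diffusions with a finite range of dependence. See~\cite{MP,GGN} for further developments, and the recent work of Bou-Rabee and Xu~\cite{BX} for a rate of convergence under the same assumption. One may ask whether this independence is only a requirement of the method, or whether the Einstein relation needs more than ergodicity. We show that it does need more, and we measure how much.

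Our starting point is the work of Bouin, Mischler and Mouhot~\cite{BMM} on kinetic equations in a half-space, which builds on~\cite{DMS,BDMMS}. There the $\sfL^2$ norm is modified by means of an elliptic resolvent, and a Nash inequality adapted to the geometry is applied to the resolvent of the density. No explicit formula, scaling or symmetry is needed. The method therefore gives estimates that are uniform over all bounded potentials and sharp in the force, and both our theorems rest on such estimates.

\subsection{The setting}

We fix a friction $\gamma>0$, a unit vector $e\in\R^d$ and a standard Brownian motion $B$. Given a potential $U$ and $\lambda\in[0,1]$, we consider two dynamics:
\begin{enumerate}
\item the \emph{overdamped Langevin dynamics}, with state $Z=X\in\R^d$:
\[
\gamma\dd X_t=\big(\lambda e-\nabla U(X_t)\big)\dd t+\sqrt{2\gamma}\dd B_t;
\]
\item the \emph{kinetic Langevin dynamics}, with state $Z=(X,V)\in\R^{2d}$:
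\[
\mathrm dX_t=V_t\dd t,\qquad \mathrm dV_t=\big(\lambda e-\nabla U(X_t)-\gamma V_t\big)\dd t+\sqrt{2\gamma}\dd B_t .
\]
\end{enumerate}
A \emph{medium} is a stationary ergodic random field $U$, independent of $B$, which is smooth and satisfies, for a deterministic constant $K$,
\begin{equation}\label{eq:K}
|U|+|\nabla U|+|\nabla^2U|\le K .
\end{equation}
The initial state $z$ is fixed and arbitrary, and ``almost surely'' refers to the joint law of the medium and of $B$. The \emph{diffusivity} is the deterministic matrix $D$ such that, for $\lambda=0$, $X_t/\sqrt t$ converges in law to the centred Gaussian with covariance $2D$ (see Proposition~\ref{prop:D}). For $U=0$ it is $\gamma^{-1}\Id$.

The \emph{mixing rate} $\alpha(L)$, $L\ge2$, is the supremum of $|\PP(E\cap E')-\PP(E)\PP(E')|$ over events $E,E'$ determined by the restrictions of $U$ to two cubes of side $L$ at distance at least $L$.

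\subsection{Main results}

\begin{definition}[Einstein relation]\label{def:ER}
The Einstein relation holds in the direction $e$ if there is a deterministic function $\epsilon(\lambda)$, tending to $0$ with $\lambda$, such that for each small $\lambda>0$
\[
\limsup_{t\to\infty}\Big|\frac{X_t}{\lambda t}-De\Big|\le\epsilon(\lambda)\quad\text{almost surely.}
\]
\end{definition}

\begin{definition}[Poisson media]
Let $\nu$ be a finite measure on $[1,\infty)$, and let $\Pi$ be a Poisson process of \emph{grains} $g=(c,R,\theta)\in\R^d\times[1,\infty)\times[0,1]$ with intensity $\mathrm dc\,\nu(\mathrm dR)\dd\theta$. A \emph{$\nu$-medium} is a medium of the form
\[
U(x)=\Phi\big(\{(c-x,R,\theta):(c,R,\theta)\in\Pi,\ |c-x|<R\}\big),
\]
with $\Phi$ measurable.
\end{definition}

Thus each grain affects the potential only in the ball $B(c,R)$. Every $\nu$-medium is a factor of a Poisson process, hence is mixing.

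\begin{theorem}[Failure of the Einstein relation]\label{theo:fail}
Let $d\ge2$, let $\eps\in(0,1)$ and assume that $\int R^d\,\nu(\mathrm dR)=\infty$. For either dynamics, there are a $\nu$-medium and $\lambda_0>0$ such that
\begin{equation}\label{eq:fail}
|\gamma D-\Id|\le\eps\qquad\text{and}\qquad\forall\,\lambda\in(0,\lambda_0],\quad\limsup_{t\to\infty}\frac{\gamma|X_t|}{\lambda t}\le\eps\quad\text{almost surely.}
\end{equation}
When $\nu(\mathrm dR)=R^{-d-1}(\log 2R)^{-1}\dd R$, this medium satisfies $\alpha(L)\lesssim1/\log L$.
\end{theorem}

\begin{theorem}[Sharpness of the counterexample]\label{theo:hold}
For either dynamics, the Einstein relation holds in all directions in each of the following cases:
\begin{itemize}
\item[(i)] \textbf{Finite moment}: $U$ is a $\nu$-medium with $\int R^d\,\nu(\mathrm dR)<\infty$.
\item[(ii)] \textbf{Logarithmic mixing}: $U$ is a medium with $\alpha(L)\lesssim(\log L)^{-8d-2}$.
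\item[(iii)] \textbf{Dimension one}: $U$ is any medium and $d=1$.
\end{itemize}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item For $d\ge2$, the relation therefore holds for all $\nu$-media if and only if $\int R^d\,\nu(\mathrm dR)<\infty$. The same moment governs the existence of a subcritical phase in Boolean percolation~\cite{Gou}. For general media the threshold lies among the powers of the logarithm, but we do not identify the critical exponent.
\item If $X_t/t$ has a deterministic limit $\ell(\lambda)$, Definition~\ref{def:ER} says that $\ell'(0)=De$, as in~\cite{GMP}. We neither assume nor prove that this limit exists. Both theorems control all the limit points of $X_t/t$.
\item In the overdamped case, the medium of Theorem~\ref{theo:fail} satisfies all the assumptions of~\cite{GMP} except the finite range of dependence. The particle is still ballistic, with a speed of exact order $\lambda$ (see~\eqref{eq:ball}), and the weak relation of~\cite{LR} still holds. The limits $t\to\infty$ and $\lambda\to0$ thus cannot be taken jointly on the scale $t=\lambda^{-2}$ to compute the mobility.
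\item Stationary environments with long structures at all scales were used in~\cite{ZM,BZZ} to disprove directional zero--one laws for non-reversible walks. Here the unforced dynamics satisfies detailed balance, and the mechanism is different: see Subsection~\ref{ss:mech}.
\end{enumerate}
\end{remarks}

\subsection{Structure of the paper}

Section~\ref{sec:over} states three semigroup estimates, recalls their proof in the overdamped case, and describes the idea of the counterexample. Section~\ref{sec:hypo} proves them in the kinetic case by the method of~\cite{BMM}. Section~\ref{sec:loc} turns them into estimates on trajectories, and Section~\ref{sec:D} identifies the mean displacement at time $\lambda^{-2}$. These sections are preparatory and adapt known arguments; see~\cite{Gad} for related kinetic Gaussian bounds. In Section~\ref{sec:fail} we estimate how many grains the particle meets, and prove Theorem~\ref{theo:fail}. Theorem~\ref{theo:hold} is proved in Section~\ref{sec:hold}, by a coarse-graining argument that needs no regeneration times.

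\section{Reminder on the overdamped dynamics}\label{sec:over}

\subsection{Three semigroup estimates}

Unless otherwise stated, constants depend only on $d$, $\gamma$, $K$ and on the exponents of the moments involved. Until Section~\ref{sec:D}, $U$ is any smooth potential satisfying~\eqref{eq:K}. We write $P^\lambda_z,E^\lambda_z$ for the law of the dynamics in this potential started from $z=(x,v)$, and $S_\lambda(t)f(z):=E_z^\lambda f(Z_t)$. With $M$ the standard Gaussian density, we set
\[
W:=U-\lambda e\cdot x,\qquad \mathrm d\mu_\lambda:=e^{-W}M(v)\dd x\dd v,\qquad\mu:=\mu_0,\qquad\omega(v):=e^{|v|^2/3}.
\]
In the overdamped case, the variable $v$ and the factor $M\dd v$ are omitted, and $\omega:=1$.

Let $\nabla^*:=-\Div+\nabla W\cdot{}$ and $\cA:=\nabla^*\nabla$, acting on functions of $x$. The two generators are
\[
\cL_\lambda=-\gamma^{-1}\cA\qquad\text{and}\qquad\cL_\lambda=v\cdot\nabla_x-\nabla W\cdot\nabla_v+\gamma(\Delta_v-v\cdot\nabla_v).
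\]
The semigroup $S_\lambda$ contracts every $\sfL^p(\mu_\lambda)$, and $C_c^\infty$ is a core for its generator in $\sfL^2(\mu_\lambda)$ (see~\cite[Chapter~5]{HN} for the kinetic case). Densities with respect to $\mu_\lambda$ evolve by the adjoint semigroup, which is $S_\lambda$ conjugated by $v\mapsto-v$. The following estimates thus also hold for the adjoint.

\begin{proposition}\label{prop:sg}
For both dynamics there is $c_0>0$ such that, for all $t,a\ge0$, $\lambda\in[0,1]$ and $x\in\R^d$,
\begin{align}
\|S_0(t)f\|_{\sfL^2(\mu)}&\lesssim(1+t)^{-d/4}\big(\|f\|_{\sfL^1(\mu)}+\|f\|_{\sfL^2(\mu)}\big),\label{eq:sg1}\\
\|S_\lambda(t)f\|_{\sfL^2(\mu_\lambda)}&\lesssim e^{-c_0\lambda^2t}\|f\|_{\sfL^2(\mu_\lambda)},\label{eq:sg2}\\
\|e^{a|\cdot-x|}S_\lambda(t)f\|_{\sfL^2(\mu_\lambda)}&\le e^{a^2t/\gamma}\|e^{a|\cdot-x|}f\|_{\sfL^2(\mu_\lambda)},\label{eq:sg3}
\end{align}
where the weight acts on the position variable.
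\end{proposition}

\subsection{Proof in the overdamped case}

In this subsection and in Section~\ref{sec:hypo}, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $\sfL^2(\mu_\lambda)$. Since $U$ is bounded, functions $u=u(x)$ satisfy
\begin{equation}\label{eq:nash}
\|u\|^2\lesssim\|u\|_{\sfL^1(\mu)}^{\frac4{d+2}}\|\nabla u\|^{\frac{2d}{d+2}}\quad\text{if }\lambda=0,\qquad\qquad\lambda\|u\|\lesssim\|\nabla u\|\quad\text{if }\lambda>0 .
\end{equation}
The first inequality is Nash's~\cite{Nash}. The second follows from $\lambda\int u^2e^{\lambda e\cdot x}=-2\int u\,(e\cdot\nabla u)e^{\lambda e\cdot x}$. Inserting them in $\dt\|f_t\|^2=-\frac2\gamma\|\nabla f_t\|^2$ gives~\eqref{eq:sg1} and~\eqref{eq:sg2}.

For~\eqref{eq:sg3} one uses the method of Davies~\cite{Dav}. If $\psi(x)$ is smooth and bounded with $|\nabla\psi|\le a$, then
\[
(\cL_\lambda f,e^{2\psi}f)=-\frac1\gamma\int e^{2\psi}\big(|\nabla f|^2+2f\nabla\psi\cdot\nabla f\big)\dd\mu_\lambda\le\frac{a^2}\gamma\|e^\psi f\|^2 .
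\]
We apply Gronwall's lemma and let $\psi$ approximate $a|\cdot-x|$.

\subsection{The mechanism of the counterexample}\label{ss:mech}

This subsection is heuristic and is not used in the proofs. In the laminate $A\cos(\bm\cdot x)$ with $A$ large, a forced particle slides along the grooves. If $\bm$ lies between $e_1$ and $e$, this sliding decreases $x_1$, even when $e$ is very close to $e_1$. A thick slab of laminate orthogonal to $e_1$ is then a wall for the forced particle, which has to go around it. A slab of diameter $R$ costs a time of order $R$ and is met at a rate $R^{d-1}\nu(\mathrm dR)$ per unit of height, so the mean delay is $\int R^d\nu(\mathrm dR)$. Yet a thickness $R^{1/4}$ is enough. The slabs then fill little volume, and hardly affect the diffusivity.

\section{Hypocoercive estimates}\label{sec:hypo}

We prove Proposition~\ref{prop:sg} for the kinetic dynamics.

\subsection{Modifying the norm}

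We introduce the moments
\[
\rho:=\int fM\dd v,\qquad\iota:=\int vfM\dd v,\qquad\Sigma:=\int(v\otimes v-\Id)fM\dd v,
\]
and $f^\perp:=f-\rho$. By the Cauchy--Schwarz and Gaussian Poincar\'e inequalities,
\begin{equation}\label{eq:micro}
|\iota|^2+|\Sigma|^2\lesssim\int|f^\perp|^2M\dd v\le\int|\nabla_vf|^2M\dd v .
\end{equation}
Integration by parts in $v$ gives
\begin{equation}\label{eq:mom}
\rho[\cL_\lambda f]=-\nabla^*\iota,\qquad\iota[\cL_\lambda f]=\nabla\rho-\nabla^*\Sigma-\gamma\iota .
\end{equation}
Following~\cite{BMM}, we let $\mathbf R:=(1+\cA)^{-1}$ and $u:=\mathbf R\rho$, and we define
\[
\mathcal Z:=\|f\|^2-\kappa(\nabla u,\iota),\qquad\mathcal Y:=\|f^\perp\|^2+\|\cA u\|^2+\|\nabla u\|^2=\|f-u\|^2+\|\nabla u\|^2 .
\]
Since $\|\rho\|^2=\|u\|^2+2\|\nabla u\|^2+\|\cA u\|^2$, we have $\mathcal Y\le\|f\|^2$, and $\mathcal Z$ is equivalent to $\|f\|^2$ for small $\kappa>0$.

\subsection{Time-evolution of the modified norm}

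It suffices to compute on the core $C_c^\infty$. Along the semigroup we have $\dt\|f\|^2=-2\gamma\|\nabla_vf\|^2$, and by~\eqref{eq:mom}
\[
\dt(\nabla u,\iota)=\|\nabla u\|^2+\|\cA u\|^2-(\nabla\mathbf R\nabla^*\iota,\iota)-(\nabla^2u,\Sigma)-\gamma(\nabla u,\iota).
\]
We have $0\le\nabla\mathbf R\nabla^*\le1$. Since $\nabla^2W=\nabla^2U$, Bochner's identity gives
\[
\|\nabla^2u\|^2=\|\cA u\|^2-(\nabla^2U\,\nabla u,\nabla u)\le\|\cA u\|^2+K\|\nabla u\|^2 .
\]
By~\eqref{eq:micro} and Young's inequality we obtain, for $\kappa$ small and uniformly in $\lambda$,
\begin{equation}\label{eq:hypo}
\dt\mathcal Z\le-c\,\mathcal Y .
\end{equation}

\subsection{The Nash and Hardy inequalities}

We apply~\eqref{eq:nash} to $u$ and use $\mathcal Z\lesssim\mathcal Y+\|u\|^2$. For $\lambda>0$ we get $\lambda^2\mathcal Z\lesssim\mathcal Y$, and~\eqref{eq:sg2} follows from~\eqref{eq:hypo}.

For $\lambda=0$, let $\mathfrak M$ be the sum of the $\sfL^1$ and $\sfL^2$ norms of the initial datum. As $\mathbf R$ and $S_0(t)$ contract $\sfL^1$, we have $\|u\|_{\sfL^1(\mu)}\le\mathfrak M$. Moreover $\mathcal Y\le\mathfrak M^2$. Hence $\mathcal Z\lesssim\mathfrak M^{4/(d+2)}\mathcal Y^{d/(d+2)}$, so that $\dt\mathcal Z\le-c\,\mathfrak M^{-4/d}\mathcal Z^{1+2/d}$. This proves~\eqref{eq:sg1}.

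Finally, since $\int vf^2M\dd v=2\int f\nabla_vf\,M\dd v$,
\[
(\cL_\lambda f,e^{2\psi}f)=-\int e^{2\psi}\big(\gamma|\nabla_vf|^2+2f\nabla\psi\cdot\nabla_vf\big)\dd\mu_\lambda\le\frac{a^2}\gamma\|e^\psi f\|^2 ,
\]
and~\eqref{eq:sg3} follows as before. \qed

\section{Localization estimates and ballisticity}\label{sec:loc}

\subsection{Preliminary}

In the kinetic case, a direct computation gives $\cL_\lambda\omega\le C-\omega$. Therefore
\begin{equation}\label{eq:lyap}
S_\lambda(t)\omega\le C+e^{-t}\omega .
\end{equation}
As the force is bounded, $V$ stays within a fixed distance of the Ornstein--Uhlenbeck process driven by $B$ and started from $v$. Moreover $\gamma X+V$ has a bounded drift. For both dynamics we deduce that $\sup_{s\le t}|X_s-x|\lesssim1+t+|v|+\sup_{s\le t}|B_s|$. Hence, for some constant $C_0$,
\begin{equation}\label{eq:speed}
\forall\,t\ge1,\qquad P_z^\lambda\Big(\sup_{s\le t}|X_s-x|>C_0t\Big)\lesssim\omega(v)e^{-ct}.
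\end{equation}

\begin{lemma}\label{lem:kernel}
Let $h_t^\lambda$ be the density of $Z_t$ under $P_z^\lambda$ with respect to $\mu$. Then
\begin{align}
\|e^{a|\cdot-x|}h^\lambda_t\|_{\sfL^2(\mu)}&\le C_a\,\omega(v)&&\text{for }t\in[1,4],\ a\ge0,\label{eq:short}\\
\|e^{2|\cdot-x|/\sqrt t}h_t^0\|_{\sfL^2(\mu)}&\lesssim\omega(v)\,t^{-d/4}&&\text{for }t\ge1.\label{eq:long}
\end{align}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:kernel}}]
Let $P^\circ$ be the law of the dynamics with $U=0$ and $\lambda=0$, and let $q$ be the Lebesgue density of $Z_t$ under $P^\circ$, for $t\in[1,4]$. It is a non-degenerate Gaussian, hence bounded. In the kinetic case, with $r:=e^{-\gamma t}$,
\[
q(x',v')\lesssim\exp\Big(-\frac{|v'-rv|^2}{2(1-r^2)}\Big)\lesssim e^{|v|^2/2}M(v').
\]
By Girsanov's theorem, $P_z^\lambda=G\,P^\circ$ up to time $t$, with $E^\circ G^4\lesssim1$. Thus $h_t^\lambda=E^\circ[G\,|\,Z_t=\cdot\,]\,q\,e^U/M$, and Jensen's inequality gives
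\[
\|e^{a|\cdot-x|}h_t^\lambda\|^2_{\sfL^2(\mu)}\lesssim e^{|v|^2/2}E^\circ\big[G^2e^{2a|X_t-x|}\big]\le C_ae^{|v|^2/2+Ca|v|}.
\]
This proves~\eqref{eq:short}.

For~\eqref{eq:long} we iterate over geometric times, in the spirit of~\cite{Gri}. Let $N_a(t):=t^{d/4}\|e^{a|\cdot-x|/\sqrt t}h_t^0\|_{\sfL^2(\mu)}$. By~\eqref{eq:sg1} and~\eqref{eq:short}, $N_0\lesssim\omega(v)$ on $[1,\infty)$ and $N_2\lesssim\omega(v)$ on $[1,4]$. By~\eqref{eq:sg3} between $t$ and $4t$, and the Cauchy--Schwarz inequality,
\[
N_2(4t)\lesssim N_1(t)\le\big(N_0(t)N_2(t)\big)^{1/2}\lesssim\big(\omega(v)N_2(t)\big)^{1/2}.
\]
So $N_2/\omega(v)$ is bounded, by induction.
\end{proof}

In particular $E_z^0e^{|X_t-x|/\sqrt t}\lesssim\omega(v)$ for $t\ge1$. Hence $E_z^0|X_t-x|^p\lesssim\omega(v)t^{p/2}$ for every $p\ge1$, a bound which is immediate for $t\le1$. The Markov property and~\eqref{eq:lyap} extend it to all increments, and Kolmogorov's criterion yields
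\begin{equation}\label{eq:max}
E_z^0\sup_{s\le t}|X_s-x|^p\lesssim\omega(v)\,t^{p/2}.
\end{equation}

\subsection{The forced dynamics on the diffusive scale}

For $\lambda\in(0,1]$ we set $\tau:=\lambda^{-2}$ and
\[
y_n:=\lambda X_{n\tau},\qquad\xi_n:=y_{n+1}-y_n,\qquad\Delta_n:=\sup_{s\le\tau}|\lambda X_{n\tau+s}-y_n|,\qquad\omega_n:=\omega(V_{n\tau}).
\]
We denote by $\cF_n$ the past up to time $n\tau$, the potential being fixed. For $0\le F\le1$ we define the local average
\[
[F]_x:=\lambda^d\int F(x',v')\,e^{-\lambda|x'-x|}\dd\mu(x',v').
\]

\begin{lemma}\label{lem:forced}
Uniformly in $\lambda\in(0,1]$, we have for $p,n\ge1$
\begin{align}
E_z^\lambda\Delta_0^p&\lesssim\omega(v)^{1/2},\label{eq:Delta}\\
P_z^\lambda\big(e\cdot(y_n-y_0)\le c_0n\big)&\lesssim\omega(v)\,n^{-6}.\label{eq:ball}
\end{align}
Moreover, for any function $b$ with $|b|\lesssim\omega^{1/2}$,
\begin{equation}\label{eq:spread}
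S_\lambda(\tau)|b|(z)\lesssim\omega(v)\,[\min(1,|b|)]_x^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:forced}}]
Up to time $\tau$, the density of $P_z^\lambda$ with respect to $P_z^0$ is
\begin{equation}\label{eq:gir}
G_\lambda=\exp\Big(\frac{\lambda e\cdot B_\tau}{\sqrt{2\gamma}}-\frac1{4\gamma}\Big),
\end{equation}
whose law does not depend on $\lambda$. So~\eqref{eq:Delta} follows from~\eqref{eq:max}. For $0\le F\le1$, two applications of the Cauchy--Schwarz inequality and~\eqref{eq:long} give
\begin{equation}\label{eq:spread0}
S_\lambda(\tau)F(z)\lesssim\big(S_0(\tau)F(z)\big)^{1/2}\lesssim\omega(v)^{1/2}[F^2]_x^{1/4}.
\end{equation}
With $F=\min(1,|b|)$ we have $|b|\lesssim(\omega F)^{1/2}$, and~\eqref{eq:spread} follows from~\eqref{eq:lyap} and~\eqref{eq:spread0}.

For~\eqref{eq:ball} we may assume $x=0$. Let $E:=\{\lambda e\cdot x'\le c_0n,\ \lambda|x'|\le n^2\}$ and $F:=S_\lambda((n-1)\tau)\one_E$. By~\eqref{eq:sg2},
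\[
[F^2]_0\le\lambda^d\|F\|_{\sfL^2(\mu_\lambda)}^2\lesssim e^{-2c_0n}\lambda^d\mu_\lambda(E)\lesssim n^{2d}e^{-c_0n}.
\]
By~\eqref{eq:spread0}, this gives the required bound on $P_z^\lambda(Z_{n\tau}\in E)$. Finally $P_z^\lambda(|y_n|>n^2)\lesssim\omega(v)n^{-6}$, by~\eqref{eq:Delta} with $p=6$ and~\eqref{eq:lyap}.
\end{proof}

\subsection{Time averages}

We use the strong law for martingales in the following form. If $(\zeta_n)$ is bounded in $\sfL^2$ and $\zeta_n$ is $\cF_{n+l}$-measurable for a fixed $l$, then
\begin{equation}\label{eq:slln}
\frac1N\sum_{n<N}\big(\zeta_n-E_z^\lambda[\zeta_n|\cF_n]\big)\to0\quad\text{almost surely,}
\end{equation}
as one sees by splitting the sum modulo $l$.

For large $t$ we have $|V_t|\le C+|O_t|$, where $O$ is a stationary Ornstein--Uhlenbeck process with marginal $M$. Since $\frac49<\frac12$, the ergodic theorem for $(O_{n\tau})$ bounds the averages of $\omega_n^{4/3}$. With~\eqref{eq:lyap}, \eqref{eq:Delta} and~\eqref{eq:slln}, we obtain almost surely
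\begin{equation}\label{eq:ces}
\limsup_{N\to\infty}\frac1N\sum_{n<N}\big(\omega_n^{4/3}+\Delta_n+\Delta_n^d\big)\lesssim1 .
\end{equation}
Also $\Delta_n=o(n)$, by the Borel--Cantelli lemma. Thus $X_t/(\lambda t)$ stays bounded as $t\to\infty$, and has the same limit points as $y_N/N$.

\begin{lemma}\label{lem:carne}
Almost surely, every limit point $\ell$ of $X_t/t$ satisfies $\gamma|\ell|^2\le2\lambda\,e\cdot\ell$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:carne}}]
This is a bound of Carne--Varopoulos type. By~\eqref{eq:short} and~\eqref{eq:sg3}, the $\mu_\lambda$-density of $Z_t$, multiplied by $e^{a|\cdot-x|}$, has norm $O(e^{a^2t/\gamma})$ in $\sfL^2(\mu_\lambda)$. Given $\ell$, we take $a=\gamma|\ell|/2$. For $\delta\in(0,1)$, the Cauchy--Schwarz inequality gives
\[
P_z^\lambda(|X_t-t\ell|\le\delta t)\le C_{z,\ell}\,t^{d/2}\exp\Big(t\Big[-\frac{\gamma|\ell|^2}4+\frac{\lambda e\cdot\ell}2+(a+1)\delta\Big]\Big).
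\]
If $\gamma|\ell|^2>2\lambda e\cdot\ell$ and $\delta$ is small, this is summable along $t=n\tau$. Countably many of the balls $B(\ell,\delta)$ cover all such $\ell$, and we conclude by the Borel--Cantelli lemma.
\end{proof}

\section{The diffusivity and the response at time $\lambda^{-2}$}\label{sec:D}

Let now $U$ be a medium. For a stationary field $f$ we write
\[
\langle f\rangle:=\frac1{\E\,e^{-U(0)}}\,\E\int f(0,v)\,e^{-U(0)}M(v)\dd v .
\]
For $\lambda=0$, the corresponding probability measure makes the process $(U(X_t+\cdot),V_t)$ stationary and ergodic. Its law is invariant under time reversal combined with $v\mapsto-v$; see~\cite{PV} and~\cite[Chapters~9 and~13]{KLO}.

\subsection{The corrector}

We recall a classical consequence of the ergodic theorem and of Rellich's theorem, see~\cite[Chapter~7]{JKO}. If $\nabla u$ is stationary, centred and square integrable, then almost surely
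\begin{equation}\label{eq:sub}
\int_{|x|<R}u^2\dd x=o(R^{d+2}).
\end{equation}

\begin{lemma}\label{lem:corr}
For each $i$ there is a smooth random function $\chi_i$ such that, almost surely,
\[
\cL_0(x_i+\chi_i)=0\qquad\text{and}\qquad\int_{|x|<R}\chi_i^2\dd\mu=o(R^{d+2}).
\]
Set $J_i:=\gamma^{-1}(e_i+\nabla\chi_i)$ in the overdamped case and $J_i:=\nabla_v\chi_i$ in the kinetic case. Then $J_i$ is stationary with $\langle|J_i|^2\rangle\lesssim1$, and $\iota_i:=\int J_iM\dd v$ satisfies
\begin{equation}\label{eq:flux}
\Div(e^{-U}\iota_i)=0,\qquad|\gamma\,\E\iota_i-e_i|^2\lesssim\E|\nabla U(0)|^2 .
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:corr}}]
In the overdamped case, $\chi_i$ is the usual corrector~\cite{JKO}, whose gradient is stationary, centred and square integrable. In the kinetic case, we set for $\delta\in(0,1)$
\[
\phi_\delta(z):=\int_0^\infty e^{-\delta t}E_z^0[e_i\cdot V_t]\dd t .
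\]
This field is stationary and bounded by $C_\delta(1+|v|)$. It solves $\delta\phi_\delta-\cL_0\phi_\delta=v_i$, and is smooth by H\"ormander's theorem. We multiply the equation by $\phi_\delta$ and by squared cut-offs in $v$ and $x$, integrate against $\mu$ and take expectations. Removing the cut-off in $v$, and then, after division by the volume, the one in $x$, we obtain
\[
\delta\langle\phi_\delta^2\rangle+\gamma\langle|\nabla_v\phi_\delta|^2\rangle=\langle v_i\phi_\delta\rangle=\langle\partial_{v_i}\phi_\delta\rangle .
\]
So, in mean square, $\nabla_v\phi_\delta$ is bounded and $\delta\phi_\delta\to0$. By~\eqref{eq:micro}, $\phi_\delta^\perp$ and the moments $\iota,\Sigma$ of $\phi_\delta$ are bounded as well. By~\eqref{eq:mom},
\begin{equation}\label{eq:gradrho}
\nabla\rho=\mathsf g-\Div\Sigma,\qquad\mathsf g:=\Sigma\nabla U+(\gamma+\delta)\iota-e_i .
\end{equation}
As in Section~\ref{sec:hypo}, we regularise the density and set $u_\delta:=(1-\Delta)^{-1}\rho$. Then $\nabla u_\delta=(1-\Delta)^{-1}(\mathsf g-\Div\Sigma)$ and $\rho-u_\delta=-\Div\nabla u_\delta$ are images of $\mathsf g$ and $\Sigma$ by bounded Fourier multipliers. By the spectral theorem for the group of translations, they are bounded in mean square.

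Along a subsequence, $\nabla u_\delta$ converges weakly to a centred stationary gradient $\nabla u$. Likewise $\phi_\delta-u_\delta$ converges weakly, together with its gradient in $v$, to a stationary field $\psi$. Then $\chi_i:=u+\psi$ solves $\cL_0\chi_i=-v_i$ in the sense of distributions, and is therefore smooth. Its growth is controlled by~\eqref{eq:sub} and by the ergodic theorem for $\psi^2$. The first part of~\eqref{eq:flux} follows from~\eqref{eq:mom}. For the second, note that~\eqref{eq:gradrho} gives $\E\,\mathsf g=0$, and let $\delta\to0$.
\end{proof}

\subsection{Identification of the response}

Let $b_\lambda(z):=E_z^\lambda\xi_0$. By~\eqref{eq:Delta}, we have $|b_\lambda|\lesssim\omega^{1/2}$.

\begin{proposition}\label{prop:D}
Let $D_{ij}:=\gamma\langle J_i\cdot J_j\rangle$.
\begin{itemize}
\item[(i)] For almost every $U$ and all $z$, the law of $X_t/\sqrt t$ under $P_z^0$ converges to the centred Gaussian with covariance $2D$, and $b_\lambda(z)\to De$ as $\lambda\to0$.
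\item[(ii)] We have $|\gamma D-\Id|^2\lesssim\PP\big((U,\nabla U)(0)\ne0\big)$.
\item[(iii)] If $d=1$, then $\gamma D\le\big(\E e^{U(0)}\,\E e^{-U(0)}\big)^{-1}$.
\end{itemize}
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:D}}]
(i) By It\^o's formula,
\[
e_i\cdot(X_t-x)+\chi_i(Z_t)-\chi_i(z)=\sqrt{2\gamma}\int_0^tJ_i(Z_s)\cdot\mathrm dB_s .
\]
We remove the corrector with the kernel bound, as is done for random conductances in~\cite{BP}. By~\eqref{eq:long} and Lemma~\ref{lem:corr},
\[
E_z^0|\chi_i(Z_t)|\lesssim\omega(v)t^{-d/4}\|e^{-|\cdot-x|/\sqrt t}\chi_i\|_{\sfL^2(\mu)}=o(\sqrt t).
\]
By the ergodic theorem, the time averages of $J_i\cdot J_j$ and $J_i$ converge to $\langle J_i\cdot J_j\rangle$ and $\langle J_i\rangle$. This holds for almost every $z$, hence for all $z$ since $Z_1$ has a density. The central limit theorem for continuous martingales shows that $(X_t,B_t)/\sqrt t$ converges in law to a centred Gaussian vector $(\bar X,\bar B)$. The covariance of $\bar X$ is $2D$, and that of $\bar X_i$ and $\bar B$ is $\sqrt{2\gamma}\langle J_i\rangle$.

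The rest is the argument of Lebowitz and Rost~\cite{LR}. For the stationary process started at $X_0=0$, we have
\[
\sqrt{2\gamma}B_t=\gamma X_t+\Big(V_t-V_0+\int_0^t\nabla U(X_s)\dd s\Big).
\]
Time reversal changes the sign of $X_t$ and preserves the bracketed term, so the two are uncorrelated. We multiply by $e_i\cdot X_t/t$, take expectations and pass to the limit, using~\eqref{eq:max} for uniform integrability. This gives
\begin{equation}\label{eq:JD}
\langle\iota_i\rangle=\langle J_i\rangle=De_i .
\end{equation}
By~\eqref{eq:gir} and~\eqref{eq:max}, $b_\lambda(z)=E_z^0[G_\lambda\xi_0]$ converges to the mean of $\bar X\exp(e\cdot\bar B/\sqrt{2\gamma}-1/(4\gamma))$. This mean is the covariance of $\bar X$ and $e\cdot\bar B/\sqrt{2\gamma}$, which is $De$.

(ii) Call $p$ the probability in the statement. The weight $e^{-U(0)}/\E e^{-U(0)}$ is within $C\sqrt p$ of $1$ in mean square, so $|\langle\iota_i\rangle-\E\iota_i|\lesssim\sqrt p$. We conclude by~\eqref{eq:flux} and~\eqref{eq:JD}.

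(iii) By~\eqref{eq:flux} and ergodicity, $e^{-U}\iota_1$ is a deterministic constant, which is $D\,\E e^{-U(0)}$ by~\eqref{eq:JD}. Hence $D\ge\gamma\langle\iota_1^2\rangle=\gamma D^2\,\E e^{U(0)}\,\E e^{-U(0)}$.
\end{proof}

\section{Failure of the Einstein relation}\label{sec:fail}

\subsection{The grains met by the particle}

The particle does not feel a grain before reaching it, so it cannot be guided towards it. The next lemma quantifies this. It is used in both theorems.

\begin{lemma}\label{lem:explore}
Consider a $\nu$-medium and $\lambda\in(0,1]$. Consider countably many disjoint classes of grains, defined by conditions on $(R,\theta)$, and let $\beta_k$ be the intensity of the centres of class $k$. Let $\Gamma_k$ be closed rectangular boxes with shortest side $l_k\ge1/\lambda$ and $\sum_k\beta_k|\Gamma_k|<\infty$. Assume that a grain of class $k$ with centre $c$ affects $U$ only in $c+\Gamma_k$. Then the number $N_t(k)$ of these boxes $c+\Gamma_k$ met by $X$ up to time $t$ satisfies
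\[
\limsup_{t\to\infty}\frac1{\lambda t}\sum_kl_kN_t(k)\lesssim\sum_k\beta_k|\Gamma_k|\quad\text{almost surely.}
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:explore}}]
For a possible grain $g$ in one of the classes, let $H_g$ be the hitting time of its box. With the same $B$, the trajectories in the configurations $\Pi$ and $\Pi\cup\{g\}$ coincide up to $H_g$. Let $\mathcal G_t$ be generated by $(Z_s)_{s\le t}$ and by the grains $g\in\Pi$ with $H_g\le t$. We use the Mecke formula~\cite[Chapter~4]{LP},
\[
\E\sum_{g\in\Pi}F(g,\Pi)=\int\E F(g,\Pi\cup\{g\})\dd g,
\]
where $\mathrm dg$ is the intensity and $\E$ also averages over $B$. On $\{H_g>s\}$, adding $g$ changes neither $H_g$ nor any $\mathcal G_s$-measurable variable. Hence $N_t(k)-N_0(k)$ has the $\mathcal G_t$-compensator
\[
\Lambda_t(k):=\beta_k\big(|X_{[0,t]}-\Gamma_k|-|\Gamma_k|\big),
\]
where $X_{[0,t]}$ is the range of the path. It is continuous in $t$. The Mecke formula for pairs then shows that no two boxes are first met at the same positive time. By Meyer's theorem~\cite{Mey}, counting processes with continuous compensators and no common jumps are time changes of independent Poisson processes. So $N_t(k)-N_0(k)=\mathcal N_k(\Lambda_t(k))$, where the $\mathcal N_k$ are independent Poisson processes of rate one, possibly on a larger probability space.

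Since $\lambda l_k\ge1$, the set $X_{[0,N\tau]}$ is covered by $C\big(1+(\lambda l_k)^{-1}\sum_{n<N}(\Delta_n+\Delta_n^d)\big)$ cubes of side $l_k$. By~\eqref{eq:ces}, for all large $t$ and all $k$,
\[
\Lambda_t(k)\le\bar\Lambda_t(k):=C\beta_k|\Gamma_k|(1+\lambda t/l_k).
\]
The sums $\sum_kl_kN_0(k)$ and $\sum_kl_k\mathcal N_k(\bar\Lambda_0(k))$ have almost surely finitely many non-zero terms. The increments of $t\mapsto\sum_kl_k\mathcal N_k(\bar\Lambda_t(k))$ are those of a compound Poisson process with mean $C\lambda\sum_k\beta_k|\Gamma_k|$ per unit time. The strong law of large numbers concludes the proof.
\end{proof}

\subsection{The laminate}

Let $\varphi:=\eps/4$. We choose coordinates in which $e=(\cos2\varphi,\sin2\varphi,0,\dots,0)$, and set $\bm:=(\cos\varphi,\sin\varphi,0,\dots,0)$. We write $x=(x_1,x^\perp)$ and call $x_1$ the \emph{height}.

A \emph{laminate} is a translate of $A\cos(\bm\cdot x)$. With a uniform random phase, it is a medium. The motion along $\bm$ is independent of the orthogonal motion, which is free. By Proposition~\ref{prop:D}(iii), the diffusivity is $D^+=\gamma^{-1}(\Id-(1-\delta)\bm\otimes\bm)$, where $\delta\to0$ as $A\to\infty$. We fix $A$ so large that
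\begin{equation}\label{eq:back}
\gamma\,e_1\cdot D^+e=-\sin^2\varphi+\delta\cos^2\varphi<0 .
\end{equation}

\begin{lemma}\label{lem:lam}
There is $\lambda_0>0$ such that, in any laminate, for all $\lambda\in(0,\lambda_0]$ and all integers $p,s\ge1$,
\[
P_z^\lambda\big(e_1\cdot(y_s-y_0)>0\big)\le C_{\lambda,p}\,\omega(v)\,s^{-p}.
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:lam}}]
The function $F:=\min(1,|b_\lambda-D^+e|)$ depends on $x$ only through $\bm\cdot x$, and periodically. So $[F]_x\lesssim\E\int F(0,v)M\dd v$ for every $x$ and every phase. The right-hand side tends to $0$ with $\lambda$, by Proposition~\ref{prop:D}(i). By~\eqref{eq:spread}, we get $|S_\lambda(\tau)b_\lambda-D^+e|\le\epsilon_\lambda\omega$ with $\epsilon_\lambda\to0$. Then~\eqref{eq:lyap} gives, for $n\ge l\ge1$,
\[
\big|E_z^\lambda[\xi_n|\cF_{n-l}]-D^+e\big|\le\epsilon_\lambda\big(C+e^{1-l}\omega_{n-l}\big).
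\]
Let $2c_1:=-e_1\cdot D^+e$, which is positive by~\eqref{eq:back}. We choose $\lambda_0$ such that $C\epsilon_\lambda\le c_1$ for $\lambda\le\lambda_0$. With $l:=\lceil s^{1/4}\rceil$,
\[
e_1\cdot(y_s-y_0)\le-c_1(s-l)+\sum_{n<l}|\xi_n|+\Big|\sum_{l\le n<s}\big(\xi_n-E_z^\lambda[\xi_n|\cF_{n-l}]\big)\Big|+\epsilon_\lambda e^{1-l}\sum_{n<s}\omega_n .
\]
The third term involves a sum of $l$ martingales. By Burkholder's inequality, \eqref{eq:Delta} and~\eqref{eq:lyap}, the second and third terms have moments of order $4p$ bounded by $C_p\,\omega(v)(l\sqrt s)^{4p}\le C_p'\,\omega(v)s^{3p}$. The mean of the last term is at most $C\omega(v)se^{-l}$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Construction of the medium}

Let $k_0$ be a large integer. For $k\ge k_0$ we set
\[
a_k:=\min\big(1,2^{kd}\nu([2^k,2^{k+1}))\big),\qquad w_k:=2^{k/4},\qquad r_k:=\frac{2^k}{4d}.
\]
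The assumption on $\nu$ gives $\sum_ka_k=\infty$. A grain is of \emph{class $k$} if $R\in[2^k,2^{k+1})$ and $\theta<\theta_k$, where $\theta_k$ is chosen so that the centres have intensity $\beta_k=2^{-kd}a_k$. It carries the \emph{slab} $c+[0,w_k]\times[-r_k,r_k]^{d-1}$ and the larger \emph{box} $c+\Gamma_k$, where
\begin{equation}\label{eq:vol}
\Gamma_k:=[-10w_k,10w_k]\times[-4r_k,4r_k]^{d-1},\qquad\beta_k|\Gamma_k|\lesssim2^{-3k/4}.
\end{equation}
The other grains are ignored. By~\eqref{eq:vol}, the family of slabs is locally finite.

We set $\tilde U(x):=0$ if $x$ lies in no slab. Otherwise we take the slab containing $x$ of highest class, ties being broken by $\theta$, and set $\tilde U(x):=\cos(\bm\cdot(x-c))$ with $c$ the centre of its grain. Let $\eta$ be a smooth radial probability density supported in the unit ball. We define
\[
U:=\frac{A}{\int\eta(x)\cos x_1\dd x}\;\eta*\tilde U .
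\]
This is a $\nu$-medium, and~\eqref{eq:K} holds with $K$ independent of $k_0$. A slab is \emph{intact} if it meets no other slab of equal or higher class. In an intact slab, at distance more than $1$ from its boundary, $U$ is a laminate.

By~\eqref{eq:vol} and Proposition~\ref{prop:D}(ii), we can fix $k_0$ so that $|\gamma D-\Id|\le\eps$.

Consider two cubes of side $L$ at distance at least $L$. They are affected by independent families of grains, except for the grains that affect both. The latter have $2^k\ge cL$, and bounding their mean number gives
\[
\alpha(L)\lesssim\sum_{2^k\ge cL}\beta_k2^{k(d-1)}(L+w_k)=\sum_{2^k\ge cL}a_k\big(L2^{-k}+2^{-3k/4}\big).
\]
For the particular measure $\nu$ in Theorem~\ref{theo:fail} we have $a_k\lesssim1/k$, whence $\alpha(L)\lesssim1/\log L$.

\subsection{Proof of the second estimate in~\eqref{eq:fail}}

We fix $\lambda\in(0,\lambda_0]$. In this subsection constants may depend on $\lambda$, and $k$ is large depending on $\lambda$. By stationarity we may assume $x=0$. Let $T_h$ be the hitting time of the height $h>0$. We prove that
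\begin{equation}\label{eq:slow}
T_h/h\to\infty\quad\text{almost surely.}
\end{equation}
This is enough. Indeed, every limit point $\ell$ of $X_t/t$ then has $e_1\cdot\ell\le0$, so that $e\cdot\ell\le|e-e_1||\ell|\le2\varphi|\ell|$. Lemma~\ref{lem:carne} gives $\gamma|\ell|\le4\varphi\lambda=\eps\lambda$.

\smallskip\noindent{\# \sl Step 1 (walls are met at the expected rate).}
For $j\ge1$, the \emph{level} $(k,j)$ is the height $h_j:=5jw_k$. Let $\bar x$ be the position at time $T_{h_j}$, with $\bar x:=h_je_1$ if this time is infinite. The level is \emph{clear} if $\bar x$ lies in no box of class larger than $k$. It is \emph{walled} if the region
\[
\bar x+(w_k,4w_k]\times[-3r_k,3r_k]^{d-1}
\]
contains exactly one centre of class $k$, and this centre lies in $\bar x+(2w_k,3w_k]\times[-r_k/2,r_k/2]^{d-1}$.

If the level is clear and walled, the corresponding slab is intact. Indeed, another slab of class $k$ meeting it would have its centre in the region above, and a slab of higher class meeting it would have $\bar x$ in its box.

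Let $\mathcal H_j$ be generated by $B$, by all the grains that are not of class $k$, and by the grains of class $k$ whose centre has height at most $h_j+w_k$. The point $\bar x$, and whether the level is clear, are $\mathcal H_j$-measurable. The event that the level is walled belongs to $\mathcal H_{j+1}$. Given $\mathcal H_j$, it has a deterministic probability $q_k\gtrsim a_kw_k2^{-k}$. By the strong law for martingales, almost surely as $J\to\infty$,
\begin{equation}\label{eq:walls}
\#\{j\le J:(k,j)\text{ clear and walled}\}=q_k\,\#\{j\le J:(k,j)\text{ clear}\}+o(J).
\end{equation}
A box of class $k'>k$ meets at most $5w_{k'}/w_k$ of the heights $h_j$. By Lemma~\ref{lem:explore} and~\eqref{eq:vol}, for large $t$,
\begin{equation}\label{eq:unclear}
\#\{j:T_{h_j}\le t,\ (k,j)\text{ not clear}\}\lesssim2^{-3k/4}\,t/w_k .
\end{equation}

\smallskip\noindent{\# \sl Step 2 (exceptional times).}
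With $C_0$ as in~\eqref{eq:speed}, let $s_k:=\lfloor w_k/(10C_0\tau)\rfloor$ and $t_k:=\lfloor r_k/(10C_0\tau)\rfloor$. Let $G_{n,k}$ be the event that one of the following occurs:
\begin{itemize}
\item[(a)] the particle moves by more than $r_k/10$ from $X_{n\tau}$ during $[n\tau,(n+t_k)\tau]$;
\item[(b)] for some integer $i\in[n,n+t_k]$, it moves by more than $w_k/10$ from $X_{i\tau}$ during $[i\tau,(i+s_k)\tau]$;
\item[(c)] for some integer $i\in[n,n+t_k]$, $U$ is a laminate on $B(X_{i\tau},w_k/5)$ and $e_1\cdot(y_{i+s_k}-y_i)>0$.
\end{itemize}
We bound the probabilities of (a) and (b) by~\eqref{eq:speed}. If (b) fails, the piece of trajectory in (c) coincides with the one in the laminate, to which Lemma~\ref{lem:lam} applies. With~\eqref{eq:lyap}, we obtain $P_z^\lambda(G_{n,k}|\cF_n)\lesssim\omega_n2^{-6k}$.

The level $(k,j)$ is \emph{spoiled} if $T_{h_j}<\infty$ and $G_{n,k}$ holds for $n=\lfloor T_{h_j}/\tau\rfloor$. At most $1+\Delta_n$ values of $j$ share the same $n$. By~\eqref{eq:Delta}, the conditional mean of $(1+\Delta_n)\one_{G_{n,k}}$ given $\cF_n$ is at most $C\omega_n2^{-3k}$. By~\eqref{eq:slln} and~\eqref{eq:ces}, for large $t$,
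\begin{equation}\label{eq:spoiled}
\#\{j:T_{h_j}\le t,\ (k,j)\text{ spoiled}\}\lesssim2^{-3k}\,t .
\end{equation}

\smallskip\noindent{\# \sl Step 3 (each wall causes a delay).}
A level is \emph{effective} if it is reached, clear, walled and not spoiled. Let $(k,j)$ be effective. Let $c$ be the centre of its grain, $\bar h$ the height of $c$, and $n:=\lfloor T_{h_j}/\tau\rfloor$. Since (a) fails,
\begin{equation}\label{eq:trans}
|X_t-\bar x|\le r_k/5\quad\text{and}\quad|X_t^\perp-c^\perp|_\infty\le0.7\,r_k\qquad\text{for }t\in[n\tau,(n+t_k)\tau].
\end{equation}
We claim that the height is at most $\bar h+0.4\,w_k$ at the times $i\tau$, for $i=n,n+s_k,n+2s_k,\dots$ up to $n+t_k$. For $i=n$ it is at most $h_j$. If it is at most $\bar h+0.3\,w_k$ at one of these times, the claim holds at the next one because (b) fails. If it lies between $\bar h+0.3\,w_k$ and $\bar h+0.4\,w_k$, then by~\eqref{eq:trans} the ball $B(X_{i\tau},w_k/5+1)$ is inside the intact slab. The height at the next time is then no larger, because (c) fails. This proves the claim.

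The height thus stays below $\bar h+w_k/2<h_{j+1}$ until time $(n+t_k)\tau$. Therefore
\[
I_{k,j}:=[T_{h_j},(n+t_k)\tau]\subset[T_{h_j},T_{h_{j+1}})\qquad\text{and}\qquad|I_{k,j}|\gtrsim2^k .
\]
These intervals are pairwise disjoint. This is clear within one class. Suppose that $I_{k,j}$ and $I_{k',j'}$ share a time, with $k<k'$, and let $c'$ be the centre of the grain of $(k',j')$. At that time the running maximum of the height lies in both $[5jw_k,5(j+1)w_k)$ and $[5j'w_{k'},5(j'+1)w_{k'})$. So the height of the point $\bar x$ of the level $(k,j)$ is within $10w_{k'}$ of that of $c'$. By~\eqref{eq:trans} for both levels, their transverse distance is at most $r_{k'}$. Thus $\bar x\in c'+\Gamma_{k'}$, which is impossible since $(k,j)$ is clear.

\smallskip\noindent{\# \sl Step 4 (summation over the classes).}
Almost surely, \eqref{eq:walls}, \eqref{eq:unclear} and~\eqref{eq:spoiled} hold for every large $k$. Suppose that $T_h\le C_*h$ along a sequence $h\to\infty$, for some finite $C_*$. By~\eqref{eq:unclear} there is $k_1$, depending on $C_*$, such that for each $k\ge k_1$ at least half of the levels $(k,j)$ below $h$ are eventually clear. By~\eqref{eq:walls} and~\eqref{eq:spoiled}, the number of effective levels $(k,j)$ with $h_{j+1}\le h$ is then at least
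\[
\big(c\,a_k2^{-k}-CC_*2^{-3k}\big)h-o(h).
\]
By Step 3, for every $k_2>k_1$,
\[
C_*\gtrsim\sum_{k=k_1}^{k_2}\big(c\,a_k-CC_*2^{-2k}\big).
\]
This contradicts $\sum_ka_k=\infty$. We have proved~\eqref{eq:slow}, and with it Theorem~\ref{theo:fail}. \qed

\section{Sharpness of the counterexample}\label{sec:hold}

We prove Theorem~\ref{theo:hold}. Let $L$ be a large integer. We show that for all $\lambda$ below a deterministic threshold depending on $L$,
\begin{equation}\label{eq:goal}
\limsup_{N\to\infty}\Big|\frac{y_N}N-De\Big|\lesssim(\log L)^{-1/4}\quad\text{almost surely,}
\end{equation}
which is enough. Constants are independent of $L$ and $\lambda$.

\subsection{Good and bad cells}

The \emph{cells} are the cubes $Q=L(i+[0,1)^d)$, $i\in\Z^d$, in the variable $y=\lambda x$. We denote by $aQ$ the concentric dilate of a cube $Q$. Let
\[
b_{\lambda,L}(z):=E_z^\lambda\big[\xi_0\one_{\Delta_0<L/2}\big],\qquad F:=\min(1,|b_{\lambda,L}-De|).
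\]
By~\eqref{eq:Delta}, we have $|b_\lambda-b_{\lambda,L}|\lesssim\omega^{1/2}L^{-d-9}$. So Proposition~\ref{prop:D}(i) gives, for small $\lambda$,
\begin{equation}\label{eq:EF}
\E\int F(0,v)M\dd v\lesssim L^{-d-9}.
\end{equation}
A cell $Q$ is \emph{bad} if $\lambda^d\int_{\lambda x\in2Q}FM\dd x\dd v>L^{-8}$, and \emph{good} otherwise. This depends only on the values of $U$ on $\{\lambda x\in3Q\}$. By~\eqref{eq:EF}, a cell is bad with probability at most $C/L$.

If $\lambda x$ lies in a good cell, then $[F]_x\lesssim L^{-8}+e^{-L/4}$. By~\eqref{eq:spread} and~\eqref{eq:lyap}, we deduce
\[
\big|E_z^\lambda[\xi_{n+1}|\cF_n]-De\big|\lesssim\omega_n\big(L^{-1}+\one_{\{y_n\text{ lies in a bad cell}\}}\big).
\]
In view of~\eqref{eq:slln}, \eqref{eq:ces} and H\"older's inequality, \eqref{eq:goal} follows from
\begin{equation}\label{eq:badtime}
\limsup_{N\to\infty}\frac1N\#\{n<N:y_n\text{ lies in a bad cell}\}\lesssim\frac1{\log L}\quad\text{almost surely.}
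\end{equation}

\subsection{Regular times}

A time $n$ is \emph{regular} if $e\cdot(y_{n+j}-y_n)>c_0j$ for all $j\ge L$.

\begin{lemma}\label{lem:reg}
A cube of side $l\ge L$ contains $y_n$ for at most $Cl$ regular times $n$. Almost surely, the other times have upper density at most $C/L$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:reg}}]
If $n$ is the first regular time in the cube, then $y_{n+j}$ is outside it for all $j\ge\max(L,\sqrt d\,l/c_0)$. This gives the first claim.

Let $\zeta_{n,j}$ be the indicator of $\{e\cdot(y_{n+j}-y_n)\le c_0j\}$. The number of irregular times before $N$ is at most $\sum_{j\ge L}\sum_{n<N}\zeta_{n,j}$. By~\eqref{eq:ball}, $E_z^\lambda[\zeta_{n,j}|\cF_n]\lesssim\omega_nj^{-6}$. By~\eqref{eq:ces}, these conditional means add up to at most $CN/L$ for large $N$.

For fixed $j$, the variables $\zeta_{n,j}-E_z^\lambda[\zeta_{n,j}|\cF_n]$ have variance at most $C\omega(v)j^{-6}$, and are orthogonal when the times differ by at least $j$. Their sum over $n<N$ and $j\ge L$ thus has $\sfL^2$ norm at most $C\sum_j(\omega(v)Nj^{-5})^{1/2}=O(\sqrt N)$. It is almost surely $o(N)$ along the squares. This is enough, since the count is monotone in $N$.
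\end{proof}

It remains to prove~\eqref{eq:badtime} with only the regular times counted.

\subsection{The case of logarithmic mixing}\label{ss:mix}

We use a multiscale scheme of a kind that is standard in dependent percolation. Let $k_0:=\lfloor\log L\rfloor$, $L_0:=L$ and $L_{k+1}:=(k+k_0)^2L_k$, so that $\log L_k\ge k+k_0$. The \emph{$k$-cubes} are the cubes $L_k(i+[0,1)^d)$; the $0$-cubes are the cells. A $(k+1)$-cube is \emph{bad} if it contains two bad $k$-cubes whose indices $i,i'$ satisfy $|i-i'|_\infty\ge8$. A good one thus contains at most $8^d$ bad $k$-cubes.

Whether a $k$-cube $Q$ is bad depends only on the values of $U$ on $\{\lambda x\in3Q\}$. Let $p_k$ be the probability of this event, and let $q:=4d+1$. The assumption on $\alpha$ gives
\begin{equation}\label{eq:rec}
p_{k+1}\le(k+k_0)^{4d}\big(p_k^2+C(k+k_0)^{-2q}\big),\qquad p_0\le C/L .
\end{equation}
For $L$ large, induction yields $p_k\le(k+k_0)^{-q}$.

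Given $N$, define $\bar k$ by $L_{\bar k}\le N<L_{\bar k+1}$. By~\eqref{eq:ces}, the polygonal path $y_0,\dots,y_N$ has length at most $CN$ for large $N$. The probability that some $k$-cube within distance $CL_{k+1}$ of $y_0$ is bad is $O((k+k_0)^{2d-q})$, which is summable in $k$. So for large $N$ the path visits no bad $\bar k$-cube. Each bad cell that it visits then lies in a bad $k$-cube contained in a good $(k+1)$-cube, for some $k<\bar k$.

The path visits at most $CN/L_{k+1}$ of the $(k+1)$-cubes. By Lemma~\ref{lem:reg}, the number of regular times $n<N$ spent in bad cells is at most
\[
C\sum_{k<\bar k}\frac N{L_{k+1}}\,L_k\lesssim\frac N{k_0}.
\]
This proves~\eqref{eq:badtime} in case (ii).

\subsection{The case of Poisson media}

A grain is \emph{large}, and of class $k$, if $R\in[2^k,2^{k+1})$ with $2^k\ge L/\lambda$. We take $\lambda$ so small that $\int_{R\ge L/\lambda}R^d\,\nu(\mathrm dR)\le1/L$. A cell $Q$ is \emph{touched} if the ball of a large grain meets $\{\lambda x\in3Q\}$. This has probability at most $C/L$.

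Whether $Q$ is bad is a function of the grains whose ball meets $\{\lambda x\in3Q\}$. We call $Q$ \emph{locally bad} if this function returns ``bad'' once the large grains are deleted. The two notions agree for cells that are not touched, so $Q$ is locally bad with probability at most $C/L$. Being locally bad depends only on the grains with $\lambda c\in7Q$. The scheme of Subsection~\ref{ss:mix} therefore applies to the locally bad cells, with independence in place of mixing in~\eqref{eq:rec}. The regular times spent in these cells have upper density at most $C/\log L$.

If $y_n$ lies in a cell touched by a grain of class $k$, then $X_{n\tau}\in c+\Gamma_k$, where now $\Gamma_k:=[-5\cdot2^k,5\cdot2^k]^d$. By Lemma~\ref{lem:reg}, each such box accounts for at most $C\lambda2^k$ regular times. Since $\lambda N\tau=N/\lambda$, Lemma~\ref{lem:explore} bounds the upper density of the regular times spent in touched cells by
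\[
C\limsup_{N\to\infty}\frac\lambda N\sum_{2^k\ge L/\lambda}2^kN_{N\tau}(k)\lesssim\int_{R\ge L/\lambda}R^d\,\nu(\mathrm dR)\le\frac1L .
\]
Every bad cell is locally bad or touched, so~\eqref{eq:badtime} holds in case (i).

\subsection{The case of dimension one}

For large $N$, the points $y_0,\dots,y_N$ lie in $[-CN,CN]$. The number of bad cells that meet this interval is at most
\[
2L^8\lambda\int_{|\lambda x|\le CN+2L}FM\dd x\dd v .
\]
By the spatial ergodic theorem and~\eqref{eq:EF}, this is at most $C'N/L^2$ for large $N$. Each cell accounts for at most $CL$ regular times. This proves~\eqref{eq:badtime} in case (iii), and completes the proof of Theorem~\ref{theo:hold}. \qed

\end{document}
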